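\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bfA}{\mathbf A}\newcommand{\bfF}{\mathbf F}\newcommand{\bfQ}{\mathbf Q}
\newcommand{\bfR}{\mathbf R}\newcommand{\bfZ}{\mathbf Z}\newcommand{\bfT}{\mathbf T}
\newcommand{\Oo}{\mathcal O}\newcommand{\mS}{\mathcal S}\newcommand{\mV}{\mathcal V}
\newcommand{\fp}{\mathfrak p}\newcommand{\fn}{\mathfrak n}\newcommand{\fm}{\mathfrak m}
\newcommand{\fx}{\mathfrak x}\newcommand{\fy}{\mathfrak y}\newcommand{\ov}{\overline}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Ord}{Ord}\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\pr}{pr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}\newtheorem{cor}[thm]{Corollary}\newtheorem{lemma}[thm]{Lemma}
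\theoremstyle{definition}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Bounding the Asai Selmer group]{The Asai $L$-function of a Bianchi modular form bounds its Selmer group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the characteristic ideal of the Asai Selmer group of an ordinary Bianchi newform divides the $p$-adic Asai $L$-function. The divisibility is integral and holds in every weight $k\ge2$, at split primes satisfying large image and local genericity conditions. At the near-central critical value it gives the upper bound predicted by the Bloch-Kato conjecture, with an automorphic period. This includes elliptic curves over imaginary quadratic fields.

The proof uses no Euler system. We realise the $p$-adic $L$-function as the boundary value of a cohomology class on $U(2,2)$ which is supported on the reducible locus. The $p$-adic Langlands correspondence for $\GL_2(\bfQ_p)$ then forces the divisibility.
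\end{abstract}
\maketitle

\section{Introduction}
The link between Bernoulli numbers and cyclotomic class groups has two halves. Ribet's half produces ideal classes when $p$ divides a Bernoulli number. Herbrand's half says that there are none when it does not. Generalisations of the second half, which bound a Selmer group by an $L$-value, usually come from an Euler system in the \'etale cohomology of a variety. For the Asai representation of a general Bianchi modular form no such variety is known. We show in this paper how to obtain the bound from the topology of locally symmetric spaces instead.

Let $K$ be an imaginary quadratic field and $\pi$ the automorphic representation of $\GL_2(\bfA_K)$ generated by a newform of weight $k\ge 2$. Ghate \cite{Gh} proved that the critical values of its Asai $L$-function are algebraic up to a period. For ordinary $\pi$, Loeffler and Williams \cite{LW} interpolated them by a $p$-adic measure $L_p$. Our main result, Theorem \ref{main}, is that the dual Selmer group $X$ over the cyclotomic Iwasawa algebra $\Lambda$ is torsion and
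$${\rm char}_\Lambda(X)\ \text{ divides }\ L_p\ \text{ in }\Lambda .$$
For even $k$ and trivial central character, specialising to the near-central point gives
$${\rm length}\ H^1_\Sigma(\bfQ,\As^+(\rho_\pi)(k-1)\otimes E/\Oo)\ \le\ {\rm ord}_\varpi\,L^{\rm int}(\As^+(\pi))$$
(Corollary \ref{BK}). When the level is prime to its conjugate this is one of the two inequalities in the Bloch-Kato conjecture as formulated by Berger \cite[Conjecture 4.2]{Ber}. For elliptic curves over $K$ it implies that the Selmer group vanishes for a density one set of split primes (Corollary \ref{ell}).

We do not prove the opposite inequality, which is the one that \cite{Ber} aims at. We also need $p$ to be split and ordinary, and we do not treat $\As^-$. The period of the conjectural motive is replaced throughout by the period of $\pi$ in degree one.

Berger \cite{Ber} and Dummigan \cite{Du} showed how conjectural congruences on ${\rm GSp}_4$ and $U(2,2)$ would produce Selmer classes. Vanishing of adjoint Selmer groups has been obtained by patching, for abelian surfaces in the appendix of \cite{CG} and for regular algebraic representations in \cite{AHTW}. That method does not involve the Asai $L$-value. I know of no bound in the literature for the Asai Selmer group of a non-base-change Bianchi form in terms of its $L$-value.

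The proof has three parts. The first is to push the Eisenstein class of the Siegel threefold forward to a class $\Theta$ of degree $5$ on $U(2,2)$. The \'etale version of this class was introduced by Cauchi \cite{Ca}. We show that its restriction to the boundary computes $L_p$, and that it is supported, in a derived sense, where the four-dimensional Galois representation is reducible (section \ref{s7}). The use of a class that detects only lifted forms goes back to Hida \cite{Hi}; see also \cite{TU}. The idea that congruences can give upper bounds appears in work of Urban \cite{Ur}.

The second part shows that every class with this support has divisible boundary value (sections \ref{s5}, \ref{s6} and \ref{s8}). We let a two-dimensional piece of the local representation at $p$ become irreducible. Its reducibility parameter $z$ then factors in two ways. Pa\v{s}k\=unas' theory writes $z$ as a composite of two maps whose cokernels are Hida modules. Ribet's method writes $z=\delta y$, where $\delta$ measures the Selmer group. Comparing the two factorisations gives the divisibility. Our use of $U(2,2)$ follows \cite{ACC}, and the local-global compatibility argument follows \cite{BD,Pan}; see also \cite{Iv}.

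The third part, which we give first, chooses auxiliary primes making a relaxed Selmer module cyclic in codimension one (section \ref{s4}). This is what allows us to define $\delta$.

No Eisenstein series attached to $\pi$ is used. This is why we can treat weight $2$, where the only critical point corresponds to an Eisenstein series of irregular weight.

\section{Tensor induction and Selmer groups}\label{s2}
Let $p\ge7$ split in $K$ as $\fp\ov\fp$. Let $E/\bfQ_p$ be a large finite extension with ring of integers $\Oo$, uniformizer $\varpi$ and residue field $\bfF$. We write $\epsilon$ for the cyclotomic character and $c$ for a complex conjugation. Frobenius elements and class field theory are normalised geometrically.

Let $f$ be a newform of weight $k\ge2$ and level $\fn$ prime to $p$, generating $\pi$, whose eigenvalues at $\fp$ and $\ov\fp$ are units. Let $\rho_\pi:G_K\to\GL_2(\Oo)$ have the eigenvalues of $f$ as traces of Frobenius. (This is the dual of the representation in \cite{Ber}.) Put $N\bfZ=\fn\cap\bfZ$, and let $\Sigma$ be the set of primes dividing $N\,{\rm disc}(K)$.

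For $\rho:G_K\to\GL_2(A)$, the representation $\As^+(\rho)$ extends $\rho\otimes\rho^c$ to $G_\bfQ$, with $c$ interchanging the factors. Put
$$\rho'=\rho^{c\vee}\epsilon^{-3},\qquad V(\rho)=\As^+(\rho)(3).$$
Then $V(\rho)|_{G_K}=\Hom(\rho',\rho)$, and $V(\rho)^{c=1}$ has rank one. We call $\rho$ ordinary if it is equipped with stable lines at $\fp$ and $\ov\fp$. In that case $\rho|_{G_\fp}$ and $\rho'|_{G_\fp}$ have subcharacters $\chi_1,\chi_1'$ and quotients $\chi_2,\chi_2'$. We define
$$F^1=\Hom(\chi_2',\chi_1)\ \subset\ F^2=\Hom(\rho',\chi_1)\ \subset\ V(\rho).$$

Let $\Lambda=\Oo[[1+p\bfZ_p]]$. Fix a power of $\ov\epsilon$, and let $\kappa:G_\bfQ\to\Lambda^\times$ be its universal deformation unramified outside $p$. Put $\rho_\Lambda=\rho_\pi\kappa\epsilon^{-1}$, so that
$$V(\rho_\Lambda)=\As^+(\rho_\pi)(1)\otimes\kappa^2 .$$
By means of $\kappa^2$ we identify $\Lambda$ with an even component of $\Oo[[\bfZ_p^\times]]$. Every even component arises in this way. Let $\ov\rho$ and $\ov V$ be the reductions of $\rho_\Lambda$ and $V(\rho_\Lambda)$. We assume throughout:
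\begin{itemize}
\item[(H1)] The image of $\ov\rho_\pi\times\ov\rho_\pi^c$ contains a conjugate of $\SL_2(\bfF_p)\times\SL_2(\bfF_p)$.
\item[(H2)] No ratio of two different entries of $(\ov\chi_1,\ov\chi_2,\ov\chi_1',\ov\chi_2')$ equals $1$ or $\ov\epsilon$.
\item[(H3)] $H^0(\bfQ_\ell,\ov V^\vee(1))=0$ for $\ell\in\Sigma$.
\end{itemize}
Here $\rho_\pi$ is ordinary with respect to its unramified lines \cite[Corollary 5.5.2]{ACC}. By (H1), $\ov V$ is absolutely irreducible and $\ov\rho'$ is not a twist of $\ov\rho$.

Call $q\notin\Sigma$ \emph{auxiliary of level $n$} if $q$ splits in $K$, $q\equiv1\bmod p^n$, and Frobenius above $q$ has four distinct eigenvalues on $\ov\rho\oplus\ov\rho'$. Then $H^*(\bfQ_q,\ov V)=0$. Let $Q$ be a finite set of such primes. Let $\rho$ be an ordinary deformation of $\ov\rho$ over a complete Noetherian local ring $A$, unramified outside $\Sigma\cup Q\cup\{p\}$. Write $A^*$ for the Pontryagin dual of $A$. For $i=1,2$ let $X^i(\rho)$ be the Pontryagin dual of
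$$\ker\big(H^1(G_{\bfQ,\Sigma\cup Q\cup\{p\}},V(\rho)\otimes A^*)\to H^1(\bfQ_p,V(\rho)/F^i\otimes A^*)\big).$$
There is a natural surjection $X^2(\rho)\to X^1(\rho)$. The module of interest is $X=X^1(\rho_\Lambda)$.

\begin{lemma}\label{square}
The modules $X^i(\rho)$ commute with base change and do not change when $Q$ is enlarged. The module $X^1(\rho)$ is the cokernel of a square matrix.
\end{lemma}
\begin{proof}
Take the mapping fibre of the map of cochain complexes underlying the definition. Its dual is a perfect complex of $A$-modules compatible with base change. By (H1) and (H2), the groups $H^0(\bfQ,\ov V)$, $H^0(\bfQ_p,\ov V/F^i)$ and $H^2(\bfQ_p,\ov V/F^i)$ vanish. So the dual is a two-term complex of free modules with cokernel $X^i(\rho)$. The Euler characteristic formulas show that the two ranks differ by $i-1$. Independence of $Q$ follows from $H^*(\bfQ_q,\ov V)=0$.
\end{proof}

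\section{The $p$-adic $L$-function and the Bloch-Kato conjecture}\label{s3}
Let $a(\cdot)$ denote the eigenvalues of $f$, and $\omega_f$ the restriction of its nebentypus to $\bfZ$. As in \cite{LW} put
$$L^{\rm As}(f,s)=L^{(N)}(\omega_f,2s-2k+2)\sum_{m\ge1}a(m\Oo_K)m^{-s}.$$
Choose a period $\Omega$ such that $f/\Omega$ gives an integral class in degree one compactly supported cohomology. Fix an integer $d>1$ prime to $6p$ and $\Sigma$. Let $f_\alpha$ be the ordinary stabilisation of $f$, with $U_p$-eigenvalue $\alpha=\alpha_\fp\alpha_{\ov\fp}$.

Loeffler and Williams attach to these data a measure in $\Oo[[\bfZ_p^\times]]$. (Their $c$ and $k$ are our $d$ and $k-2$.) Let $L_p$ be its component in $\Lambda$. Let $0\le j\le k-2$, and let $\chi$ have $p$-power conductor and $\chi(-1)=(-1)^j$. By \cite[Theorem 7.5]{LW} the value of the measure at $x^j\chi(x)$ is an explicit multiple of $L^{\rm As}(f_\alpha,\ov\chi,j+1)/\Omega$, and the multiple is non-zero if $\chi\neq1$. If $k$ is even and $\omega_f=1$, its value at $x^{k-2}$ is
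\begin{equation}\label{interp}
(d^2-1)\,(1-p^{k-2}/\alpha)\;C\,L^{\rm As}(f_\alpha,k-1)/\Omega ,
\end{equation}
where $C\neq0$ is their archimedean constant, which depends only on $k$ and $K$.

\begin{thm}\label{main}
Assume {\rm (H1)--(H3)}. Then $X$ is a torsion $\Lambda$-module and
$$L_p\in\Fitt_\Lambda(X)={\rm char}_\Lambda(X).$$
\end{thm}

By Lemma \ref{square} this bounds the Selmer group at each critical twist by the corresponding value of $L_p$. We spell out the near-central case. Put $L^{\rm int}(\As^+(\pi))=C\,L^{\rm As}(f,k-1)/\Omega$. As in \cite{Ber}, $H^1_\Sigma$ is the Bloch-Kato Selmer group with no condition at $\Sigma$.

\begin{cor}\label{BK}
Let $k$ be even and let $\pi$ have trivial central character. Assume {\rm (H1)--(H3)} for $\ov\kappa=\ov\epsilon^{(k-2)/2}$. Then
$${\rm length}_\Oo\,H^1_\Sigma(\bfQ,\As^+(\rho_\pi)(k-1)\otimes E/\Oo)\le{\rm ord}_\varpi\,L^{\rm int}(\As^+(\pi)).$$
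\end{cor}
\begin{proof}
Put $V=\As^+(\rho_\pi)(k-1)$. The crystalline representation $(V/F^1)\otimes E$ has no invariants, and its $D_{\rm dR}$ equals ${\rm Fil}^0$. So its $H^1_f$ vanishes. Hence $H^1_\Sigma$ is contained in the dual of the specialisation of $X$ at $x^{k-2}$. The length of the latter is at most the valuation of \eqref{interp}.

Take $d\not\equiv\pm1\bmod p$. The ratio $L^{\rm As}(f_\alpha,k-1)/L^{\rm As}(f,k-1)$ is the Euler factor $(1-\alpha_\fp/\alpha_{\ov\fp})(1-\alpha_{\ov\fp}/\alpha_\fp)(1-p^{k-1}/\alpha)$. This factor and $1-p^{k-2}/\alpha$ are units by (H2).
\end{proof}

\begin{rem}\label{FE}
Suppose that $\fn$ is prime to $\ov\fn$. Then $L^{\rm As}(f,k-1)$ is the value $L(0,\pi,r^+)$ of the Langlands $L$-function \cite[\S2]{LW}. By the functional equation \cite{Ra} it differs from $L(1,\pi,r^+)$ by an archimedean constant and the square root of the conductor. It is therefore non-zero \cite{Sha}. Removing Euler factors at $\Sigma$ from $L(1,\pi,r^+)$ can only increase its valuation. So Corollary \ref{BK} gives the inequality ``$\ge$'' in \cite[Conjecture 4.2]{Ber}, for the period determined by $\Omega$.
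\end{rem}

\begin{cor}\label{ell}
Let $A/K$ be a modular elliptic curve which is not geometrically isogenous to its conjugate and whose conductor is prime to its conjugate. Then
$$H^1_\Sigma(\bfQ,\As^+(T_pA)(-1)\otimes\bfQ_p/\bfZ_p)=0$$
for a density one set of the primes that split in $K$.
\end{cor}
Modularity is proved for many curves in \cite{CN} and announced for all in \cite{OA}.
\begin{proof}
The period can be chosen independently of $p$, so $L^{\rm int}$ is a unit for almost all $p$. The theorems of Serre and Faltings give (H1) for almost all $p$.

So is (H3) true for almost all $p$. To see this, pass to a local field over which $A$ and $A^c$ are semistable. If one of them has good reduction, compare weights. If both have multiplicative reduction, use that inertia acts non-trivially on their $p$-torsion for large $p$.

By the Hasse bound, ordinarity and (H2) can fail for large $p$ only in three ways: one of $a(\fp),a(\ov\fp)$ lies in $\{0,\pm1\}$; or $a(\fp)=a(\ov\fp)$; or $a(\fp)a(\ov\fp)=1+jp$ with $|j|\le4$. These equations define proper subvarieties of the monodromy group $\GL_2\times_{\mathbf G_m}\GL_2$. So they hold on a set of density zero.
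\end{proof}

\section{Auxiliary primes}\label{s4}
Suppose we have, for each $n$, a set $Q_n$ of $g$ auxiliary primes of level $n$ not dividing $d$. Let $R_n$ be the universal ring for ordinary deformations of $\ov\rho$ unramified outside $\Sigma\cup Q_n\cup\{p\}$, and $X^i_n$ the associated modules. Let $\kappa_n$ be the product of $\kappa$ with the tautological characters of the $p$-parts of $(\bfZ/q)^\times$, $q\in Q_n$.

We patch with a fixed non-principal ultrafilter on the indices $n$, as in \cite{Sch,GN}. Given complete local rings or modules $Z_n$ with boundedly many generators, $Z_\infty$ denotes the inverse limit over $j$ of the ultraproducts of the finite objects $Z_n/\fm^jZ_n$. The representations $\rho_\pi\kappa_n\epsilon^{-1}$ give a map
$$R_\infty\to\Lambda_\infty=\Lambda[[t_1,\dots,t_g]].$$

\begin{prop}\label{aux}
The sets $Q_n$ can be chosen, with $g\ge2$, so that:
\begin{enumerate}
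\item $\dim R_\infty\le4g+4$, and the support of $X^1_\infty$ has dimension at most $4g+3$;
\item $X^1_\infty\otimes\Lambda_\infty$ vanishes at the prime $(\varpi)$;
\item $X^2_\infty\otimes\Lambda_\infty$ is cyclic at every prime of height one.
\end{enumerate}
\end{prop}
\begin{proof}
Let $L_n$ be the field cut out by $\ov\rho,\ov\rho^c$ over $K(\mu_{p^n})$. By (H1) there is $\sigma_0$ in the commutator subgroup of $G_{K(\mu_{p^n})}$ with four distinct eigenvalues on $\ov\rho\oplus\ov\rho'$. Every prime with Frobenius in $\sigma_0G_{L_n}$ is auxiliary. We use two kinds of such primes.

\emph{Taylor-Wiles primes.} By Dickson's theorem the projective image of $\ov\rho\times\ov\rho^c$ has abelianisation of exponent at most $2$. As $p\ge7$, some central element of ${\rm Gal}(L_n/K)$ acts on $\ad^0\ov\rho(1)$ by a non-trivial scalar. So restriction to $L_n$ is injective on $H^1(K,\ad^0\ov\rho(1))$. The usual Chebotarev argument gives a bounded number of auxiliary primes that kill the dual Selmer group.

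The framed local rings with fixed determinant have dimension $4$ away from $p$ \cite[Theorem 2.5]{Sho}. The ordinary rings at $\fp,\ov\fp$ are smooth of dimension $6$ by (H2). If there are $h$ places above $\Sigma\cup\{p\}$, the framed global ring is generated over their tensor product by $h+2g-4$ elements. The framing adds $4h-1$ variables. So the patched ring $R^0_\infty$ with fixed determinant has dimension at most $2g+2$. Now $R_\infty=R_\infty^0[[\Gamma]]$, where the patched abelian Galois group $\Gamma$ has rank $2g+2$. This bounds $\dim R_\infty$.

\emph{Primes for twisting.} Fix $i\in\{1,2\}$. Let $\mathcal L$ be the Selmer group of $\ov V$ for $F^i$ and $\mathcal L'\subset H^1(\bfQ,\ov V^\vee(1))$ its dual Selmer group. Put $s=\dim\mathcal L'$. By (H2), (H3) and the Greenberg-Wiles formula, $\dim\mathcal L=s+i-1$.

For $x\in\mathcal L$ and $y\in\mathcal L'$ the class $x\cup y$ is locally trivial, hence trivial. Choose cocycles linearly, and cochains $e_{x,y}$ on $G_{\bfQ,\Sigma\cup\{p\}}$ bilinearly, with $de_{x,y}=x\cup y$. For $\sigma\in\sigma_0[G_{L_n},G_{L_n}]$ define
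$$h_\sigma(x,y)=\langle(\sigma-1)^{-1}x(\sigma),y(\sigma)\rangle-e_{x,y}(\sigma).$$
We claim that the $h_\sigma$ span all bilinear forms on $\mathcal L\times\mathcal L'$. Multiplying $\sigma$ by a commutator $[\sigma_1,\sigma_2]$ of elements of $G_{L_n}$ adds
\begin{equation}\label{comm}
\langle x(\sigma_1),y(\sigma_2)\rangle-\langle x(\sigma_2),y(\sigma_1)\rangle .
\end{equation}
Restriction to $L_n$ is injective on $\mathcal L$ and $\mathcal L'$, since the central element $(-1,1)$ provided by (H1) acts by $-1$. The absolutely irreducible modules $\ov V$ and $\ov V^\vee(1)$ are not isomorphic, because $c$ has traces $-2$ and $2$ on them. So the image of $G_{L_n}$ spans $\Hom(\mathcal L,\ov V)\oplus\Hom(\mathcal L',\ov V^\vee(1))$. The claim follows, as \eqref{comm} is bilinear in this image.

Choose $s(s+i-1)$ primes $q$ whose Frobenius elements are such $\sigma$ and whose forms $h_q$ are a basis. Let $\phi_q:G_\bfQ\to\bfF_p$ be a character of conductor $q$. We may require $q$ to split in $\bfQ(\mu_p,\ell^{1/p})$ for $\ell\in\Sigma\cup\{p\}$, so that $\phi_q$ is trivial at these $\ell$.

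Consider the Selmer group for the twisting family over $\bfF[t_q]/(t_q)_q^2$. A class is given by cochains $x_0$ and $x_q\in\mathcal L$ with $dx_0=-\sum\phi_q\cup x_q$. For $y\in\mathcal L'$ the cochain
$$x_0\cup y-\sum_q\phi_q\cup e_{x_q,y}$$
is a $2$-cocycle with values in $\bfF(1)$. Its invariants at $\Sigma\cup\{p\}$ vanish by orthogonality of the local conditions. At $q$, write each $x_{q'}$ as a coboundary $da_{q'}$. The cocycle becomes cohomologous to $\sum_{q'}\phi_{q'}\cup(a_{q'}\cup y-e_{x_{q'},y})$. Only $\phi_q$ is ramified, so the invariant is a fixed non-zero multiple of $h_q(x_q,y)$.

After rescaling the variables, reciprocity gives $\sum h_q(x_q,y)=0$. Dually, $X^i_\infty\otimes\bfF[[t_q]]$ has $s+i-1$ generators which satisfy $s$ relations whose linear parts form a generic $s\times(s+i-1)$ matrix.

Let $Q_n$ consist of the primes of both kinds, for $i=1$ and $2$, enlarged to a constant size $g\ge2$. For $i=1$ the generic determinant is non-zero. So $X^1_\infty\otimes\bfF[[t_1,\dots,t_g]]$ is torsion, which gives (2). Every irreducible component of ${\rm Spec}\,R^0_\infty[[\Gamma]]$ contains ${\rm Spec}\,\bfF[[\Gamma]]$. Hence none lies in the support of $X^1_\infty$, which completes (1).

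For $i=2$ we may assume $s>0$. Restrict to a plane on which the linear part has one coordinate on the diagonal and the other just above it. The maximal minors span all forms of degree $s$. So the locus where $X^2_\infty\otimes\Lambda_\infty$ is not cyclic meets this plane in at most the closed point. It therefore has codimension at least two, which gives (3).
\end{proof}

\section{Cohomology of $U(2,2)$}\label{s5}
\subsection{Groups and levels}
Let $W=W_1\oplus W_2$ be a unimodular symplectic lattice with $W_2=\bfZ^2$ and $W_1$ its dual. Let $H=\Sp(W)$, and let $G\supset H$ be the unitary group of the skew-Hermitian space $W\otimes\Oo_K$. The stabiliser $P=MN_P\subset G$ of $W_1$ has Levi factor $M=\GL(W_2\otimes K)$. We write $Y_G,Y_H,Y_P,Y_M$ for the locally symmetric spaces. As $p\ge7$, finite subgroups of $G(\bfQ)$ have order prime to $p$. Statements proved at neat level therefore descend to the levels below.

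Write $\Oo_K=\bfZ[a]$, and put $e=(0,1)^T$ and $e'=(1,-a)^T$ in $W_2\otimes\Oo_K$. Using $\fp$, identify $G(\bfQ_p)$ with $\GL_4(\bfQ_p)$ by a basis $v_1,\dots,v_4$ of $W\otimes\bfZ_p$ such that
$$v_2=e',\qquad v_4=e,\qquad W_1=\langle v_1,v_3\rangle,\qquad v_1\perp(1,-\ov a)^T .$$
The symplectic products of $v_1$ with $v_2$ and with $e$ are units. Let $B\supset T$ be the upper triangular and diagonal subgroups, and $P_1\supset B$ the parabolic of type $(2,1,1)$.

Define $U_n\subset G(\widehat\bfZ)$ by the following conditions on $\gamma$:
\begin{itemize}
\item at $p$: $\gamma_{ii}\equiv1\bmod p^n$, and $\gamma_{ij}\equiv0\bmod p^{n(i-j)}$ for $i>j$;
\item modulo $q\in Q_n$: $\gamma$ lies in $P$, and its image in $M$ is unipotent and fixes $e'$;
\item modulo $N$: $\gamma$ lies in $P$, and its image in $M$ fixes $e$ modulo $\fn$.
\end{itemize}

We localise all cohomology at the maximal ideal of the unramified Hecke algebra attached to $\ov\rho\oplus\ov\rho'$. At $q\in Q_n$ we also localise at an ordering of the four eigenvalues, namely the one through which the functional of Proposition \ref{boundary} factors. The auxiliary primes show that the maximal ideal is generic. By \cite{CS} and \cite[Theorem 1.3]{Ko},
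\begin{equation}\label{CS}
H^i(Y_G,\bfF)=0\ \text{ for }i<4,\qquad H^i_c(Y_G,\bfF)=0\ \text{ for }i>4 .
\end{equation}

The localised cohomology at Iwahori level at $Q_n$ equals that at level prime to $Q_n$ \cite[\S\S5--6]{KT}. So we can patch as in \cite{Sch,GN}. With coefficients $E/\Oo$ and infinite level at $p$ we obtain a triangle
$$\Pi_c\to\Pi\to\Pi_\partial$$
of complexes of smooth representations of $\GL_4(\bfQ_p)\times\Delta$, with admissible cohomology. Here $\Delta=\bfZ_p^{4g}$ is the group of diamond operators at $Q_n$, and $\partial$ is the Borel-Serre boundary. The derived invariants of the $p^j$-torsion under an open subgroup are the ultraproducts of the corresponding complexes at finite level. Put
$$S=\Oo[[T(1+p\bfZ_p)\times\Delta]],\qquad \dim S=4g+5 .$$

\subsection{Ordinary parts}
We write $\Ord_B$ and $\Ord_{P_1}$ for derived ordinary parts \cite[\S5.2]{ACC}. A character $(\theta_j)$ of $T(\bfQ_p)$ is labelled by the Galois characters $(\theta_j\epsilon^{1-j})$. For an ordinary cusp form these are the diagonal characters at $\fp$, starting with the subrepresentation. We need two residual characters:
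$$\psi=(\ov\chi_1',\ov\chi_1,\ov\chi_2',\ov\chi_2),\qquad\psi^\sharp=(\ov\chi_1,\ov\chi_1',\ov\chi_2',\ov\chi_2).$$
We always localise $\Ord_{P_1}$ at their last two entries.

\begin{prop}\label{bdry}
We have $H^i(\Ord_{P_1}\Pi_\partial)=H^i(\Ord_B\Pi_\partial)_{\psi^\sharp}=0$ for $i\ge4$, and $H^i(\Ord_B\Pi_\partial)_\psi=0$ for $i\ge5$. At finite level the ordinary boundary cohomology at $\psi$ and $\psi^\sharp$ vanishes in degrees $\ge6$.
\end{prop}
\begin{proof}
Only the stratum of $P$ contributes \cite[Theorem 2.4.2]{ACC}. So $\Pi_\partial$ is a finite sum of complexes $\Ind_P^G\Pi_M$. Here $\Pi_M$ is the patched cohomology of $Y_M$ at some tame level, localised at $\ov\rho$ or $\ov\rho'$.

This cohomology lives in degrees $1$ and $2$. So the dual of its ordinary part is a two-term complex of free $S$-modules. Specialise it at the trivial character of $\Delta$ and a dominant non-parallel weight. We get cohomology of a fixed level, which is torsion because there are no cusp forms of such a weight. The differential is therefore injective, and the ordinary part of $\Pi_M$ lies in degree $1$ only.

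Filter the induction by Bruhat cells as in \cite[\S5.3]{ACC}. The cells are indexed by the coordinate planes, that is, by two-element subsets $I\subset\{1,2,3,4\}$. The cell $I$ contributes the ordinary part of $\Pi_M$, shifted by
$$l(I)=\#\{(i,j):i\in I,\ j\notin I,\ i<j\}$$
and twisted by $\prod\epsilon(t_j/t_i)$ over the same pairs. Comparing central characters, the product of the labels outside $I$ must be $\det\ov\rho|_{G_\fp}$ or $\det\ov\rho'|_{G_\fp}$. By (H2) this leaves $I=\{1,3\},\{2,4\}$ for $\psi$, with $l(I)=3,1$. For $\psi^\sharp$ it leaves $I=\{1,4\},\{2,3\}$, with $l(I)=2$. This proves the statements about $B$.

For $P_1$, the orbits containing the planes $\{1,2\}$ and $\{3,4\}$ are excluded in the same way. The other orbits fibre over the projective line of $\langle v_1,v_2\rangle$, and $\Ord_{P_1}$ is computed fibre by fibre. The computation is the same, except that the pair $(1,2)$ is omitted from $l(I)$. The shift is then at most $2$.
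\end{proof}

We now recall what we need about $\GL_2(\bfQ_p)$. Let $R_p$ be the universal pseudodeformation ring of $\ov\chi_1+\ov\chi_1'$. By (H2) its reducibility ideal has a single generator $z$. The corresponding block consists of two principal series. Their ordinary parts are the first two entries of $\psi$ and of $\psi^\sharp$.

\begin{thm}[Pa\v{s}k\=unas]\label{pas}
The ring $R_p$ acts functorially on the locally admissible representations $\tau$ in this block, with the following properties.
\begin{enumerate}
\item There are functorial compact $R_p$-modules $M_1,M_2$ and maps $u:M_1\to M_2$, $v:M_2\to M_1$ with $uv=z$ and $vu=z$.
\item The cokernels of $u$ and $v$ are the duals of $(H^0\Ord\tau)_\psi$ and $(H^0\Ord\tau)_{\psi^\sharp}$. On them $R_p$ and the completed group ring of the torus have the same image. If $H^1\Ord\tau=0$ then $u$ and $v$ are injective.
\item Suppose an admissible unitary Banach representation in the block contains the tensor product of an irreducible unramified representation and an irreducible algebraic one. Then $R_p$ acts on this subspace through the trace of the associated crystalline representation.
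\end{enumerate}
\end{thm}
Here $M_i=\Hom(\tau,J_i)$ for the two injective envelopes $J_i$. Statements (1) and (2) come from the description of the centre and from the exact sequences $0\to\Ind J_T\to J_i\to J_{i'}\to0$, where $J_T$ is an injective envelope for the torus \cite[\S\S7--8]{Pa}. The kernels of $u,v$ are dual to the Jacquet module, which is a twist of $H^1\Ord\tau$ \cite{Em}. For (3) see the proof of \cite[Theorem 3.5.5]{Pan}. These references fix the central character. Since $p$ is odd, one reduces to that case by twisting.

By \eqref{CS} and Proposition \ref{bdry}, $\Ord_{P_1}\Pi$ has cohomology only in degree $4$, and all of it comes from $\Pi_c$. From now on $\tau$ is the part of $H^4(\Ord_{P_1}\Pi)$ in our block. We put $D={\rm coker}(u)$ and $D^\sharp={\rm coker}(v)$. Let $\mathcal C$ be the perfect complex of $S$-modules obtained by patching $\mathcal C_n=R\Gamma(Y_G(U_n),\Oo/p^n)^{\rm ord}_\psi$.

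\begin{cor}\label{modules}
The maps $u,v$ are injective. The finite $S$-modules $D$ and $D^\sharp$ have projective dimension at most one, and $\mathcal C=R\Hom_S(D,S)[-4]$. The dual of $D^\sharp$ is a quotient of $H^4(\Ord_B\Pi_c)_{\psi^\sharp}$.
\end{cor}
\begin{proof}
At $\psi$ and $\psi^\sharp$ we have $H^{4+j}(\Ord_B\Pi)=H^j\Ord\tau$. This vanishes for $j>0$ by \eqref{CS} and Proposition \ref{bdry}. So $u,v$ are injective, and the dual Hida complexes are resolutions of $D$ and $D^\sharp$. These resolutions have length at most one, because at finite level only degrees $4$ and $5$ occur. The formula for $\mathcal C$ follows from self-duality of finite group rings. The last assertion is the vanishing of $H^4(\Ord_B\Pi_\partial)_{\psi^\sharp}$.
\end{proof}

\section{Construction of elements in Selmer groups}\label{s6}
Let $\tau_n$ be the analogue of $\tau$ at tame level $U_n^p$, before patching. Let $\tau_n^!\subset\tau_n$ be the image of compactly supported cohomology. Let $\bfT_n$ be the complete local algebra of endomorphisms of $\tau_n^!$ generated by the unramified Hecke operators, $\Delta$, the last two factors of $T(\bfQ_p)$, and $R_p$.

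\begin{lemma}\label{dense}
The algebra $\bfT_n$ embeds in a product of fields indexed by $P_1$-ordinary cuspidal representations. For each of these, the Galois representation $r$ has $r(G_\fp)\subset P_1$ up to conjugacy. Its last two diagonal characters lift $\ov\chi_2',\ov\chi_2$, and $R_p$ acts through the trace of its two-dimensional block. The traces of $r$ generate $\bfT_n$ topologically.
\end{lemma}
\begin{proof}
Let $L_0$ be the group of integral points of the Levi factor of $P_1$. By \eqref{CS}, degree $4$ is the top degree with compact supports. So the $P_1$-ordinary completed $H^4_c$ is a quotient of a finite sum of copies of the continuous functions on $L_0$. Hence $L_0$-algebraic vectors are dense in it, and in its image in completed $H^4$. Moreover this image, with $p$ inverted, surjects onto $\tau^!_n$.

We keep density if, for each weight of $\GL_2$, we use only sufficiently negative and generic weights of the other two factors. The resulting weights of $G$ are dominant, and all their Kostant translates are non-parallel on $M$. For them the boundary does not contribute in characteristic zero \cite[Theorem 2.4.11]{ACC}. Since $4$ is the bottom degree without supports, the algebraic vectors are classical. They are therefore cuspidal and unramified at $p$.

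The shape of $r|_{G_\fp}$ is given by \cite[Theorem 3.1.2]{CN}, and the action of $R_p$ by Theorem \ref{pas}(3). Finally, the diagonal blocks at $\fp$, and the four characters at each $q\in Q_n$, are residually disjoint. So they are cut out by idempotents defined over the ring generated by traces.
\end{proof}

Let $\mathcal A$ be the image of $\bfT_n[G_K]$ under the product of these representations. By \cite[Theorem 1.4.4]{BC} it is a generalised matrix algebra for $\ov\rho\oplus\ov\rho'$. Choose orthogonal idempotents $e_1,\dots,e_4$ in the image of $\bfT_n[G_\fp]$ lifting the projectors on the four characters of $\psi$. Then $e_2,e_4$ belong to $\ov\rho$, and $e_1,e_3$ to $\ov\rho'$. Put
$$B_n=e_2\mathcal Ae_1,\qquad C_n=e_1\mathcal Ae_2,\qquad I_n=B_nC_n\subset\bfT_n .$$

\begin{prop}\label{ribet}
There are $b_p\in B_n$ and $c_p\in C_n$ such that:
\begin{enumerate}
\item $z=b_pc_p$;
\item $B_nc_p$ kills the image in $\tau_n$ of the $B$-ordinary $H^4_c$ at $\psi^\sharp$;
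\item $\bfT_n/I_n$ is a quotient of $R_n$;
\item there is a surjection $X^2_n\to B_n/I_nB_n$, and $b_p$ lies in the image of the kernel of $X^2_n\to X^1_n$.
\end{enumerate}
Moreover $B_n/(I_nB_n+\bfT_nb_p)$ is a quotient of $X^1_n$.
\end{prop}
\begin{proof}
Write $r_{ij}=e_ire_j$. By Lemma \ref{dense}, $r_{ij}$ vanishes on $G_\fp$ when $i>j$ and $(i,j)\neq(2,1)$. The two $\Ext^1$ groups between $\ov\chi_1$ and $\ov\chi_1'$ are one-dimensional. So $r_{21}(G_\fp)$ and $r_{12}(G_\fp)$ span cyclic modules \cite[Theorem 1.5.5]{BC}. Let $b_p,c_p$ be generators. Their product generates the reducibility ideal of the two-dimensional block, which gives (1) after scaling.

The density argument of Lemma \ref{dense} also applies to $B$. At an ordinary cusp form of type $\psi^\sharp$ the line of $e_2$ is $G_\fp$-stable, so $c_p$ vanishes. This proves (2).

Modulo $I_n$ the diagonal blocks of $\mathcal A$ are a deformation $\rho$ of $\ov\rho$ and its partner $\rho'$. As $r_{42}$ and $r_{31}$ vanish on $G_\fp$, the deformation $\rho$ is ordinary. Since traces generate, we get (3).

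The off-diagonal block gives a cocycle $b$ on $G_K$ with values in $\Hom(\rho',\rho)\otimes B_n/I_nB_n$. Its class stays non-zero under each non-zero map $\lambda:B_n/I_nB_n\to R_n^*$ \cite[Theorem 1.5.5]{BC}.

We next show that it descends to $V(\rho)$. This is the sign argument of \cite[Theorem 5.1]{Ber} in a family. Consider the anti-involution $\gamma\mapsto\epsilon^{-3}(\gamma)c\gamma^{-1}c$ of $\mathcal A$. On each irreducible $r$ it is the adjoint for a symmetric pairing \cite[Theorem 1.2]{BCs}. Conjugating the matrix units does not affect the class of $b$. So we may assume that the anti-involution interchanges those of $\rho$ and $\rho'$ \cite[Lemma 1.8.2]{BC}. It then acts on the off-diagonal block by transposition, and $b(c\gamma c)=-b(\gamma)^T$. Minus transposition is the action of $c$ on $V(\rho)$, as required.

Since $r_{41}$ and $r_{43}$ vanish on $G_\fp$, the class of $\lambda\circ b$ satisfies the condition $F^2$. Dualising gives the surjection in (4). As $H^0(\bfQ_p,\ov V/F^2)=0$, the class satisfies the condition $F^1$ exactly when $\lambda\circ r_{21}$ is a coboundary on $G_\fp$. Such a coboundary is zero, as one sees by evaluating at $e_2$. So the condition $F^1$ holds if and only if $\lambda(b_p)=0$. This proves the remaining statements.
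\end{proof}

The numbers of generators of $B_n$ and $C_n$ are bounded by dimensions of global $\Ext^1$ groups, which do not depend on $Q_n$. So we can form $\bfT=\bfT_\infty$, $B_\infty$, $C_\infty$ and $I=I_\infty$.

Every class in $\tau$ comes from $\Pi_c$, so $\bfT$ acts on $\tau$, and hence on $M_1$ and $M_2$. This action extends that of $R_p$. Indeed, vectors of bounded level killed by a fixed power of the maximal ideal generate only finitely many representations, all of finite length. By Nakayama's lemma $M_1$ and $M_2$ are finite over $\bfT$. Proposition \ref{ribet} passes to the limit, and by Corollary \ref{modules} its second part becomes
\begin{equation}\label{sharp}
B_\infty c_p\cdot D^\sharp=0 .
\end{equation}

\section{An Eisenstein class on $U(2,2)$}\label{s7}
In this section $n$ is fixed and the coefficient ring is $A=\Oo/p^n$. Let $\bfZ_{(d)}$ be the ring of rationals with denominator prime to $d$, and $\bfA'$ the finite adeles away from $d$. Put $\Gamma_H=H(\bfZ_{(d)})$ and $\Gamma_G=G(\bfZ_{(d)})$. By weak approximation,
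$$R\Gamma(Y_G(U_n),A)=R\Hom_{\Gamma_G}(C_c(G(\bfA')/U_n),A).$$

\subsection{Construction}
We use a version of the topological polylogarithm; compare \cite{BKL}. The solenoid
$$\mathbb S=(W_\bfR\times W_{\bfA'})/W_{\bfZ_{(d)}}$$
is a limit of $4$-tori under multiplication by the integers prime to $d$. These include $p$, so $R\Gamma(\mathbb S,A)=A$. Hence
$$R\Gamma_c(\mathbb S\setminus\mathbb S[d],A)=(A^{\mathbb S[d]}/A)[-1].$$
Let $\mS$ be the module of Schwartz functions on $W_{\bfA'}$ vanishing at $0$. The transversal $W_{\bfA'}\setminus0$ avoids $\mathbb S[d]$ and gives a Gysin map $\mS\to R\Gamma_c(\mathbb S\setminus\mathbb S[d],A)[4]$. Compose it with the functional $d^4\delta_0-\sum_{w\in\mathbb S[d]}\delta_w$. We obtain
$$\xi\in\Ext^3_{\Gamma_H\times Z}(\mS,A),$$
for any group $Z$ of positive rationals prime to $d$, acting by scalars.

The same construction for $W_2$ gives a class $\xi_2$ of degree $1$. It sends the characteristic function of a torsion point to the class of the corresponding $d$-smoothed Siegel unit. This is because both arise from the unique trace-compatible system of classes on punctured $2$-tori with the given residues.

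Let $\mV$ be the compact induction of $\mS$ from $H(\bfA')$ to $G(\bfA')$. Let $\mathcal X_H\subset\mathcal X_G$ be the symmetric spaces, and let $j:\Gamma_G\times^{\Gamma_H}\mathcal X_H\to\mathcal X_G$ be the natural map, of codimension $2$. An element of $\mV$ is non-zero on only a locally finite family of translates of $\mathcal X_H$. So we have maps of equivariant complexes of sheaves on $\mathcal X_G$,
$$\mV\to j_!\mS\xrightarrow{\ \xi\ }j_!A[3]\to A[5].$$
Their composite is a class $\Xi\in\Ext^5_{\Gamma_G\times Z}(\mV,A)$.

Put $m=p^n\prod_{q\in Q_n}q$. Let $\varphi_2$ be the characteristic function of $e+mN\widehat W_2$, and let $\varphi=1_{\widehat W_1}\otimes\varphi_2$. Modulo $m$, elements of $H\cap U_n$ lie in $N_P$. At $p$ this holds because $\langle v_1,v_2\rangle$ is non-degenerate and $v_1^\perp\cap\langle v_1,v_2,v_3\rangle=W_1$. So $H\cap U_n$ fixes $\varphi$, and $\varphi$ defines a $U_n$-fixed vector of $\mV$. Evaluating $\Xi$ on this vector gives
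$$\Theta_n=\iota_*\xi(\varphi)\in H^5(Y_G(U_n),A),\qquad\iota:Y_H(H\cap U_n)\to Y_G(U_n).$$

\subsection{Support}
Let $\ell\nmid dmN$ be split in $K$. Put $\mathcal Y=\GL_4(\bfQ_\ell)\times^{\Sp_4(\bfQ_\ell)}\bfQ_\ell^4$, and let $s_\ell$ be scaling by $\ell$ on the second factor. Write $\lambda_1,\dots,\lambda_4$ for the universal Satake parameters and $\lambda_J=\prod_{j\in J}\lambda_j$.

\begin{lemma}\label{local}
For an integer $w$ independent of $\ell$, the operator $\prod_{|J|=2}(\ell^ws_\ell-\lambda_J/\lambda_{J^c})$ kills the spherical Schwartz functions on $\mathcal Y$.
\end{lemma}
\begin{proof}
The operator is defined over $\bfZ[1/\ell]$. So we may use complex coefficients and work in $L^2(\mathcal Y)$. This space is induced from the stabiliser $\SL_2\ltimes N_3$ of a non-zero vector, where $N_3$ is a Heisenberg group. Let $N_5\supset N_3$ be the unipotent radical of the parabolic of type $(1,2,1)$.

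The group $\SL_2$ acts on $N_5/N_3\cong\bfQ_\ell^2$ in the standard way. By Fourier transform, $L^2(N_5/N_3)$ is induced from a character of the full upper unipotent group of $\GL_4$. This character depends only on the entries $(1,2)$ and $(3,4)$. Hence $L^2(\mathcal Y)$ is parabolically induced from a unitary representation of $\GL_2\times\GL_2$.

Modulo $\SL_2$, scaling is left translation by ${\rm diag}(\ell,\ell,\ell^{-1},\ell^{-1})^{\pm1}$. This element is central in $\GL_2\times\GL_2$. The unitarily normalised scaling operator therefore acts through it, and the Satake isomorphism gives the relation.
\end{proof}

For $\ell\equiv1\bmod N$, scaling $\varphi$ by $\ell^{-1}$ at the primes dividing $m$ is the action of a diamond operator $\langle\ell\rangle$ in the centre of $M\cap H$. Define the Hecke operator
$$P_\ell=\prod_{|J|=2}(\ell^w\langle\ell\rangle-\lambda_J/\lambda_{J^c}).$$

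\begin{prop}\label{support}
Let $\ell_1,\dots,\ell_h$ be distinct primes as above, congruent to $1$ modulo $N$. Then $\Theta_n$ lifts to $H^5$ of the Koszul cochain complex of $P_{\ell_1},\dots,P_{\ell_h}$ on $R\Gamma(Y_G(U_n),A)$.
\end{prop}
\begin{proof}
Let $Z$ be generated by the $\ell_i$. Let $\mV'\subset\mV$ consist of the functions which are invariant under each $\bfZ_{\ell_i}^\times$ and supported on vectors with non-zero $p$-component. The local factor of $\mV'$ at $\ell_i$ is $A$-free, and modulo $\varpi$ it is torsion-free over $\bfF[s_{\ell_i}^{\pm1}]$. So $\mV'$ is flat over $A[Z]$.

Consequently $\Xi$ comes from a class in $\Ext^5_{\Gamma_G}(\mV'_Z,A)$, where $\mV'_Z$ denotes the coinvariants. There $s_{\ell_i}$ acts on our vector as $\langle\ell_i\rangle$. By Lemma \ref{local}, the map $C_c(G(\bfA')/U_n)\to\mV'_Z$ kills the image of each $P_{\ell_i}$. It therefore extends to the Koszul chain complex.
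\end{proof}

\subsection{Restriction to the boundary}
Let $\Phi_n\in H^2(Y_M(M\cap U_n),A)$ be the push-forward of $\xi_2(\varphi_2)$ from the modular curve of $M\cap H=\GL_2$. Let $\Lambda_n$ be the group ring over $A$ of the $p$-part of $(\bfZ/m)^\times$. It is a quotient of $\Lambda_\infty$.

\begin{lemma}\label{LW}
There is an ordinary eigenfunctional $\mu_n:H^2(Y_M(M\cap U_n),A)\to\Lambda_n$, with Galois representation $\rho_\pi\kappa_n$, such that $\mu_n(\Phi_n)$ is a unit multiple of $L_p$ modulo $(t_1,\dots,t_g)$.
\end{lemma}
\begin{proof}
Apply transpose-inverse and conjugate by ${\rm diag}(m,1)$. Then $\Phi_n$ becomes the pull-back of the element $\sum_{t\in(\bfZ/m)^\times}\Xi_{m,at}\otimes[t]$ of \cite[\S3]{LW}, up to a factor $2$. Here $t$ indexes connected components, and $\Xi_{m,at}$ is the push-forward of a Siegel unit class translated by $at/m$.

Let $f_Q$ be a stabilisation of $f_\alpha$ at $Q_n$. Let $\mu_n$ be the pairing with the twist of $f_Q/\Omega$ by $\kappa_n$, through the moment map of \cite[\S5]{LW}. If $Q_n$ were empty, $\alpha^{-n}\mu_n(\Phi_n)$ would be the definition of $L_p$ modulo $p^n$, up to the same factor.

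Setting all $t_i=0$ amounts to applying that definition to the sum of the translates of $f_Q$ by $at/m'$, where $m'=m/p^n$ and $t\in(\bfZ/m')^\times$. This sum is again a $U_p$-eigenform, so it gives a measure. We compare the two measures at finite order characters by the unfolding of \cite[\S7]{LW}. The unfolding involves only the coefficients $a(h\Oo_K)$ with $h\in\bfZ$. Stabilising at $q$ removes three Euler factors. The translates multiply $a(h\Oo_K)$ by a Ramanujan sum, which contributes a fourth.

Up to a unit, the total factor at $q$ is $\prod_\gamma(1-q^{e_\gamma}\gamma)$. Here $\gamma$ runs over the Frobenius eigenvalues on $V(\rho_\Lambda)$ and $e_\gamma\in\{0,1\}$. This is a unit because $q$ is auxiliary.
\end{proof}

\begin{prop}\label{boundary}
There is an eigenfunctional $\beta_n:H^5(\mathcal C_n)\to\Lambda_n$ such that $\beta_n(\Theta_n)$ is a unit multiple of $\mu_n(\Phi_n)$. Its Galois representation is $\rho\oplus\rho'$ with $\rho=\rho_\pi\kappa_n\epsilon^{-1}$.
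\end{prop}
\begin{proof}
\emph{Step 1: the functional.} In the Grassmannian at $p$ consider the Schubert line $\mathbb L$ of planes between $\langle v_1\rangle$ and $\langle v_1,v_2,v_3\rangle$. Let $\mathbb L^0\subset\mathbb L$ be the $B(\bfZ_p)$-orbit of $W_1$. Restrict a class to the boundary stratum of $P$ and then to $\mathbb L$. The closed point of $\mathbb L$ does not contribute at $\psi$, by the proof of Proposition \ref{bdry}. So the inclusion of the sections supported on $\mathbb L^0$ is an isomorphism on ordinary parts at $\psi$ \cite[\S5.3]{ACC}.

Now evaluate at $W_1$ and integrate over $N_P\cap B$, which has entries $(1,2)$, $(1,4)$ and $(3,4)$. This gives an equivariant map $\beta$ from $H^5(\mathcal C_n)$ to the ordinary part of $H^2(Y_M,A)$.

The remaining entry of $N_P$ defines a homomorphism $\eta(\gamma)=\gamma_{32}/p^n$ from $U_n$ to $A$, and so a class in degree one. Let $\pr:Y_P(P\cap U_n)\to Y_M(M\cap U_n)$ be the natural $4$-torus bundle. Suppose that the restriction of a class $y$ to $\mathbb L$ is supported on $\mathbb L^0$. Then $\beta(y)$ is the ordinary projection of $\pr_*(y\cup\eta)$.

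We normalise $\beta$ by this formula. By the Satake transform for the top cohomology of $N_P$, an eigensystem $\sigma$ on $Y_M$ then corresponds to $\sigma\epsilon^{-2}\oplus(\sigma\epsilon^{-2})'$ on $Y_G$. At $p$ the labels are those of the cell $\{1,3\}$, in the order $\psi$. At $q\in Q_n$ we are evaluating on the closed cell, which is also equivariant.

\emph{Step 2: only one boundary component of $Y_H$ contributes.} The groups $H$ and $G$ have the same split torus and the same relative roots. So $\iota$ extends to the Borel-Serre compactifications, preserving strata, and $\iota_*$ commutes with restriction to the Siegel strata. The boundary components of $Y_H$ correspond to Lagrangian planes.

The points of $\mathbb L\setminus\mathbb L^0$ and their $U_n$-translates reduce to $\langle v_1,v_2\rangle$, which is not Lagrangian. So $\Theta_n|_{\mathbb L}$ is supported on $\mathbb L^0$.

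Let $N_P^-$ be opposite to $N_P$. At primes dividing $mN$, the $U_n$-orbit of $W_1$ is its orbit under $U_n\cap N_P^-$. Such a translate is Lagrangian exactly when the element of $N_P^-$ lies in $H$. At the other primes $H(\bfZ_\ell)$ is transitive on Lagrangians. Thus exactly one adelic boundary component of $Y_H$ lies over $Y_P(P\cap U_n)$. It remains to integrate $\xi(\varphi)\cup\eta$ over the $3$-torus fibres of this component, which belong to $N_H=N_P\cap H$.

\emph{Step 3: the integral.} The projection of $\mathbb S$ to the solenoid of $W_2$ has acyclic fibres, and $d^2$ points of $\mathbb S[d]$ lie over each $d$-torsion point. As $\varphi_2(0)=0$, we get on $P\cap H$
$$\xi(\varphi)=d^2\,\xi_2(\theta(\varphi)).$$
Here $\theta$ is the Gysin map along the fibres. It has degree $2$ and takes values in Schwartz functions on $W_{2,\bfA'}$.

Let $\nu,\nu'\in N_H\subset\Hom(W_2,W_1)$ fix $\varphi$. They act on the fibre over a rational point $x$ as translations by $\nu x$ and $\nu'x$. So $\theta(\varphi)(\nu\wedge\nu')(x)$ is the signed count, weighted by $\varphi(\cdot,x)$, of the rational points in the parallelogram spanned by $\nu x,\nu'x$. That is,
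$$\theta(\varphi)(\nu\wedge\nu')(x)=\pm\det(\nu x,\nu'x)\int_{W_1}\varphi(w,x)\,dw .$$

On the support of $\varphi_2$ we have $x\equiv e\bmod p^n$. The three lines $\langle e\rangle$, $\langle v_2\rangle$ and $v_1^\perp\cap W_2$ are distinct modulo $p$. Hence $\nu\mapsto\nu e$ is an isomorphism from $(N_H\cap B)(\bfZ_p)$ to $W_1\otimes\bfZ_p$. It follows that the $3$-form $\eta\wedge\det(\nu e,\nu'e)$ is unimodular on $N_H\cap U_n$ at $p$. On the identity component the fibre integral is therefore a unit times $\xi_2(\varphi_2)$.

Consider the component of $\gamma\in\GL_2(\bfA')$, with $\gamma_p=1$. The covolume of the lattice in $N_H$ is multiplied by $|\det\gamma|^3$, and the integral over $W_1$ by $|\det\gamma|^{-1}$. The product is $|\det\gamma|_K$. Thus $\beta(\Theta_n)$ is a unit times the projection of $(\epsilon\circ\det)\,\Phi_n$, where $\epsilon$ is viewed as a character of the ideles of $K$.

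Finally put $\beta_n=\mu_n\circ(\epsilon\circ\det)^{-1}\circ\beta$. On $Y_M$ this functional has eigensystem $\sigma=\rho_\pi\kappa_n\epsilon$, and $\sigma\epsilon^{-2}=\rho$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s8}
The following lemma compares the two factorisations of $z$.

\begin{lemma}\label{algebra}
Let $T$ be a complete Noetherian local ring, and let $z=\delta y$ lie in its maximal ideal. Let $u:M_1\to M_2$ and $v:M_2\to M_1$ be injective maps of finite $T$-modules with $uv=z$ and $vu=z$. Suppose that $D={\rm coker}(u)$ is finite over a regular local ring $S$ acting through the image of $T$. Let $J\subset T$ be an ideal. Assume that:
\begin{enumerate}
\item the cokernels of $u$ and $v$ have depth at least $\dim S-1$, and $y$ kills ${\rm coker}(v)$;
\item $D/(J,\delta)D$ has codimension at least two over $S$.
\end{enumerate}
Then the image of $\Ext^1_S(D/JD,S)\to\Ext^1_S(D,S)$ lies in $\delta\Ext^1_S(D,S)$.
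\end{lemma}
\begin{proof}
We may assume that $\delta$ is not a unit. Both $\delta$ and $y$ are injective on $M_2$, because $z$ is. Apply $u$ to the inclusion $yM_1\subset vM_2$ and cancel $y$. We find $uM_1\subset\delta M_2$, so $u=\delta u'$.

Put $D'={\rm coker}(u')$. Multiplication by $\delta$ on $D$ factors as a surjection $\pr:D\to D'$ followed by an injection $i:D'\to D$. The kernel of $\pr$ is killed by $\delta$, and the cokernel of $i$ is $M_2/\delta M_2$.

The module $M_2/zM_2$ is an extension of the two cokernels in (1). So $M_2$ has depth at least $\dim S$, and $M_2/\delta M_2$ has projective dimension at most one over $S$. Hence $i^*$ is surjective on $\Ext^1_S(\cdot,S)$, and
$$\pr^*\Ext^1_S(D',S)=\delta\Ext^1_S(D,S).$$
The kernel of $D/JD\to D'/JD'$ is killed by $J$ and $\delta$, so it has codimension at least two by (2). Every class in $\Ext^1_S(D/JD,S)$ therefore comes from $D'/JD'$. Its image lies in $\pr^*\Ext^1_S(D',S)$.
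\end{proof}

Patch the classes $\Theta_n$ and the functionals $\beta_n$. We obtain
$$\Theta\in H^5(\mathcal C)=\Ext^1_S(D,S),\qquad\beta_\infty:H^5(\mathcal C)\to\Lambda_\infty .$$
Put $L_\infty=\beta_\infty(\Theta)$. We claim that
\begin{equation}\label{goal}
L_\infty\in\Fitt_{\Lambda_\infty}(X^1_\infty\otimes\Lambda_\infty).
\end{equation}
The ideal is principal by Lemma \ref{square}. So it suffices to check \eqref{goal} at each height one prime $\fx$ of $\Lambda_\infty$. By Proposition \ref{aux}(2) we may assume that $\varpi\notin\fx$.

We may also assume that $L_\infty\neq0$. The Hecke operators act on $H^5(\mathcal C)$ through their action on $D$. So $\beta_\infty$ is linear for a homomorphism $\bfT\to\Lambda_\infty$. By Proposition \ref{boundary} this homomorphism kills $I$ and induces our map $R_\infty\to\Lambda_\infty$. We also write $\fx$ for the corresponding primes of $\bfT$ and $S$.

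Let $\ov\bfT$ be the image of $\bfT$ in ${\rm End}(D)$, a finite $S$-algebra. It carries a pseudocharacter of the abstract group $\prod_nG_K$. The elements $\ell^w\langle\ell\rangle$ define a character $\zeta$ of this group. Let $J\subset\ov\bfT$ be generated by the elements
$$P(\gamma)=\prod_{|J'|=2}\big(\zeta(\gamma)-\lambda_{J'}(\gamma)/\lambda_{J'^c}(\gamma)\big),\qquad\gamma\in\prod_nG_{K(\mu_N)},$$
where the $\lambda_j(\gamma)$ are the roots of the characteristic polynomial of $\gamma$.

\begin{lemma}\label{red}
Every prime $\fy\subset\fx$ of $\ov\bfT$ containing $J$ contains $I$.
\end{lemma}
\begin{proof}
Otherwise the representation $r$ over the residue field of $\fy$ is absolutely irreducible. This field has characteristic zero, and the Zariski closure $\mathcal G$ of the image of $r\times\zeta$ is reductive.

In $\Lambda_\infty$ the image of $\zeta$ contains a non-trivial power of each $1+t_i$. As $g\ge2$ and $\fx$ has height one, $\zeta$ has infinite image modulo $\fx$, and hence modulo $\fy$. So $\zeta$ is non-trivial on the connected centre of $\mathcal G$.

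This centre acts on $r$ by scalars, so all the ratios $\lambda_{J'}/\lambda_{J'^c}$ equal $1$ on it. But $P$ vanishes on the identity component of $\mathcal G$. This forces $\zeta=1$ on the connected centre, a contradiction.
\end{proof}

By Propositions \ref{aux}(1) and \ref{ribet}(3), $\dim\bfT/I<\dim S$. So Lemma \ref{red} shows that $D/JD$ is $S$-torsion at $\fx$.

Choose finitely many generators $P(\gamma_i)$ of $J$. By Chebotarev's theorem they are limits of operators $P_{\ell_{i,n}}$ as in Proposition \ref{support}. Patching the Koszul complexes, we lift $\Theta$ to $H^5$ of the Koszul complex of the $P(\gamma_i)$ on $\mathcal C$. By Corollary \ref{modules} this complex is dual to one whose homology is the Koszul homology of $D$. That homology is torsion at $\fx$. So at $\fx$ the group $H^5$ in question is $\Ext^1_S(D/JD,S)$, and
\begin{equation}\label{lift}
\Theta\in{\rm im}\big(\Ext^1_S(D/JD,S)_\fx\to\Ext^1_S(D,S)_\fx\big).
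\end{equation}

Let $O$ be the localisation of $\Lambda_\infty$ at $\fx$. By Proposition \ref{aux}(3), the module $X^2_\infty\otimes O$ is generated by a single element of $X^2_\infty$. By Proposition \ref{ribet}(4) and Nakayama's lemma, the image $b$ of this element generates $B_{\infty,\fx}$. The module $X^1_\infty\otimes O$ is also cyclic, so its annihilator $\mathfrak a$ is its Fitting ideal. By Proposition \ref{ribet}(4) again, the image of $b_p$ in $B_\infty\otimes O$ lies in $\mathfrak ab$.

More precisely, $X^2_{\infty}$ is already cyclic over the localisation of $R_\infty$ at $\fx$. We can therefore write $b_p=\delta b$ with $\delta\in\bfT_\fx$ congruent modulo $I$ to an element killing $X^1_{\infty,\fx}$. The image of $\delta$ in $O$ then lies in $\mathfrak a$. Put $y=bc_p$, so that $z=\delta y$.

Complete at $\fx$ and apply Lemma \ref{algebra}. Its first hypothesis holds by Corollary \ref{modules} and \eqref{sharp}.

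For the second, let $\fy\subset\fx$ be a prime of $\ov\bfT$ containing $J$ and $\delta$. It contains $I$ by Lemma \ref{red}. We have $B_{\infty,\fy}\neq0$, because $z=b_pc_p$ is injective on $M_{2,\fy}\neq0$. So $B_\infty/(IB_\infty+\bfT b_p)$ is non-zero at $\fy$. By the last part of Proposition \ref{ribet}, $\fy$ lies in the support of $X^1_\infty$. This support has dimension at most $4g+3=\dim S-2$ by Proposition \ref{aux}(1), as required.

The lemma and \eqref{lift} show that $\Theta$ is divisible by $\delta$ at $\fx$. Applying $\beta_\infty$ gives $L_\infty\in\mathfrak a$. This proves \eqref{goal}.

Now set $t_1=\dots=t_g=0$. Lemmas \ref{square} and \ref{LW} and Proposition \ref{boundary} give $L_p\in\Fitt_\Lambda(X)$. For all but finitely many $\chi$ of $p$-power conductor and the relevant parity, $L^{\rm As}(f_\alpha,\ov\chi,k-1)$ is non-zero by the functional equation and \cite{Sha}. So $L_p\neq0$, and $X$ is torsion. Since $X$ is the cokernel of a square matrix, its Fitting ideal is its characteristic ideal. \qed

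\end{document}
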